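\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb,stmaryrd,geometry}

\newcommand{\cco}{\llbracket}
\newcommand{\ccf}{\rrbracket}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}

\title{Kinetic walks for undirected connectivity in small space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random walk decides with almost no memory whether two vertices of an undirected graph are connected, but it is diffusive and takes quadratic time on sparse graphs. For $n$ vertices and $m\geq n$ edges, the best known trade-off is time $\tilde O(m+n^2/S)$ in space $S$. We show that this trade-off is not optimal. For every $\varepsilon>0$, we give a randomized algorithm that runs in space $\tilde O(S)$ and time $\tilde O\big(m(1+n^2/(mS))^{1/2+\varepsilon}\big)$. In particular, on sparse graphs, time $O(n^{3/2+\varepsilon})$ is achieved in polylogarithmic space. The main tool is a kinetic walk, defined on any graph, which passes between two marked vertices at distance $L$ at a rate $L^{-1/2}$, up to a logarithm, instead of $L^{-1}$. It is applied recursively to random graphs that are sampled by thinning.
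\end{abstract}

\section{Introduction}

The simple random walk on an undirected graph $G$ with $n$ vertices and $m$ edges has transitions
\[\Pro(X_{i+1}=y\mid X_i=x)\ =\ \frac{\1_{\{x\sim y\}}}{\deg x}\,.\]
Aleliunas, Karp, Lipton, Lov\'asz and Rackoff \cite{AKLLR} proved in 1979 that it covers its connected component in mean time $O(mn)$. It therefore decides whether two vertices $s$ and $t$ are connected while storing only a position and a clock. A breadth-first search takes linear time, but needs linear memory. The gap between the two is already visible on a path, where the walk needs $n^2$ steps to travel a distance $n$.

How much time is needed for a given amount $S$ of memory has been studied since the work of Broder, Karlin, Raghavan and Upfal \cite{BKRU}, who obtained time $\tilde O(m^2/S)$ with short walks between stored landmarks. This was improved by Barnes and Feige \cite{BarnesFeige}, by Feige \cite{Feige} and finally by Kosowski \cite{Kosowski}, who reached $\tilde O(m+n^2/S)$ with Metropolis walks. For $m=O(n)$ all these bounds read $\tilde O(n^2/S)$, so that in polylogarithmic space none of them improves on the simple walk. Reingold's algorithm \cite{Reingold} is deterministic, but slower. Lower bounds are known only for restricted automata \cite{BBRRT,Edmonds}, while a quantum algorithm achieves time $\tilde O(n)$ in logarithmic space \cite{AJPW}. To the best of our knowledge, it has remained open whether the classical term $n^2/S$ can be improved by a polynomial factor, and in particular whether sparse graphs can be handled in time $n^{2-c}$ and polylogarithmic space for some $c>0$.

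In Monte Carlo sampling, a standard remedy for diffusive behaviour is to give the walker a velocity \cite{DHN}. Monmarch\'e \cite{Monmarche} develops this idea in discrete space. His Zig-Zag walk advances as long as its moves are accepted and reverses its velocity when one is refused. Such one-dimensional steps are composed in a sweep over the coordinates, and thinning avoids most of the expensive evaluations. On an arbitrary graph, however, there is no direction in which to persist.

Here we put the Zig-Zag walks on the edges. Each edge carries a counter, whose velocity is the side of the edge on which the walker stands, so that reversing the velocity means crossing the edge. The resulting dynamics preserves the uniform law and is faster than diffusive on every graph. It has to remember the counters that it has touched, and so we only run it for a short time. This is enough to replace a Markov kernel by another one on about $k$ times fewer states, at a cost multiplied by about $\sqrt k$, where the simple walk would cost a factor $k$. Iterating with a polylogarithmic $k$, we solve the connectivity problem in space $\tilde O(S)$ and time
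\[\tilde O\big(m\,R^{1/2+\varepsilon}\big)\,,\qquad R=\max\Big(1,\frac{n^2}{mS}\Big)\,,\]
for any $\varepsilon>0$. The bound of \cite{Kosowski} is $\tilde O(mR)$, so the question above has a positive answer.

Section~\ref{S-walk} defines the walk on a fixed graph and proves the main estimate, Theorem~\ref{T-flux}. Section~\ref{S-coarse} uses it to coarse-grain a kernel that is known only through a sampler. Section~\ref{S-algo} contains the algorithm and the main result, Theorem~\ref{T-main}. Several ingredients have precedents. The walk is a discrete form of event-chain Monte Carlo with one factor per edge \cite{BKW,MKK}. The square root is the one that governs the true self-avoiding walk on the line \cite{APP,Toth}, whose link with event chains was observed in \cite{Maggs}. Landmarks come from \cite{BKRU}, the recursive shrinking of a graph that is never stored appears in \cite{NSW}, and our first kernel follows \cite{Kosowski,NOSY}. The new parts are the estimate on arbitrary graphs and the recursion that exploits it. All proofs are self-contained.

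\bigskip

\noindent\textbf{Notations.} The input is a simple undirected graph on $\cco1,n\ccf$, and $m$ is the maximum of $n$ and its number of edges. It is stored in read-only adjacency arrays, so that the degree and the $i$-th neighbour of a vertex are available in unit time. Algorithms run on a random access machine with words of $O(\log n)$ bits. Random bits can be read only once, and space is the number of bits of working memory. The notation $\tilde O$ hides powers of $\log n$. For a matrix $F$ we write $F(A,B)=\sum_{x\in A,y\in B}F(x,y)$.

\section{A kinetic walk on a finite graph}\label{S-walk}

\subsection{Definition}

Let $H$ be a finite simple graph without isolated vertices, and $\vec E$ its set of oriented edges. For $e\in\vec E$, denote by $o(e)$ its origin and by $\bar e$ the opposite edge. A \emph{rotation} is a permutation $\sigma$ of $\vec E$ that acts as a single cycle on the edges leaving each vertex. Fix an integer $M\geq1$ and set $\kappa=2M+1$. An \emph{environment} is a family of counters $a_e\in\cco-M,M\ccf$ with $a_{\bar e}=-a_e$. We write $a^{+e}$ for the environment obtained by adding $1$ to $a_e$, hence subtracting $1$ from $a_{\bar e}$.

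A state is a pair $\omega=(e,a)$, and its \emph{position} is $o(e)$. Set
\[K(e,a)\ =\ \begin{cases}(e,a^{+e})&\text{if }a_e<M,\\ (\bar e,a)&\text{if }a_e=M,\end{cases}
\qquad\sigma(e,a)=(\sigma e,a)\,,\qquad \Theta(e,a)=(e,-a)\,.\]
The kinetic walk is the map $\Phi_\sigma=\sigma K$. A step with $a_e=M$ is called a \emph{crossing}, and these are the only steps that change the position. In words, the walker turns around its vertex and raises the counters one after the other, until it meets a full counter and crosses that edge.

To see the link with \cite{Monmarche}, fix $e_0\in\vec E$, set $X=a_{e_0}$, and set $V=1$ or $V=-1$ according to whether $e=e_0$ or $e=\bar e_0$. Then $K$ maps $(X,V)$ to $(X+V,V)$ if $|X+V|\leq M$, and to $(X,-V)$ otherwise. This is the Zig-Zag walk for the uniform law on $\cco-M,M\ccf$.

Checking the two cases in the definition of $K$ shows that $\Theta K$ is an involution, that is
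\begin{equation}\label{E-invol}
K\Theta K\ =\ \Theta\,.
\end{equation}
Hence $\Phi_\sigma$ is a permutation of the states. It preserves the measure $\mu$, defined as the product of the counting measure on $\vec E$ and the uniform probability on environments.

\subsection{Excursions}

Let $T$ be a non-empty set of vertices, called \emph{terminals}. An \emph{exit state} is a state $\omega=(e,a)$ with $o(e)\in T$ and $a_e=M$. Its \emph{excursion} is the trajectory $\omega_i=\Phi_\sigma^i\omega$ up to the first time $\tau\geq1$ at which the position is in $T$. This time is finite, since $\Phi_\sigma$ permutes a finite set. For $o(e)\in T$, let $\Pro_e$ be the law of the excursion from $(e,a)$, where $a_e=M$ and the counters of the other edges are independent and uniform. Then $\sum_e\Pro_e$ is the image of $\kappa\mu$ restricted to the exit states. For $x,y\in T$, define the flux
\[F_\sigma(x,y)\ =\ \sum_{e\,:\,o(e)=x}\Pro_e(\text{the excursion ends at }y)\,.\]

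\begin{prop}\label{P-exc}
For all $x,y\in T$, $F_\sigma(x,y)=F_{\sigma^{-1}}(y,x)$. Moreover, for every vertex $z$,
\begin{equation}\label{E-Kac}
\sum_{e\,:\,o(e)\in T}\E_e(\tau)\ \leq\ \kappa|\vec E|\,,\qquad
\sum_{e\,:\,o(e)\in T}\Pro_e(\text{the excursion crosses into }z)\ \leq\ \deg z\,.
\end{equation}
\end{prop}

\begin{proof}
Given an excursion, set $\omega'_i=\Theta K\omega_{\tau-1-i}$ for $0\leq i<\tau$. Since $K\omega_j=\sigma^{-1}\omega_{j+1}$, the states $\omega_i'$ and $\omega_{\tau-i}$ have the same position. By \eqref{E-invol},
\[\Phi_{\sigma^{-1}}\omega_i'\ =\ \Theta\sigma^{-1}\omega_{\tau-1-i}\,.\]
This is $\omega'_{i+1}$ if $i<\tau-1$, and it has the position of $\omega_0$ if $i=\tau-1$. The last step of an excursion is a crossing, so $\omega_0'$ is an exit state. Its excursion for $\sigma^{-1}$ thus visits the same positions in reverse order. Applying the construction twice gives back $\omega_0$. It is therefore a bijection between the excursions from $x$ to $y$ for $\sigma$ and those from $y$ to $x$ for $\sigma^{-1}$, which proves the first claim.

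For $0\leq i<\tau$, the state $\omega_0$ is the first one with a terminal position on the backward orbit of $\omega_i$. So the sets $\{\omega_0,\dots,\omega_{\tau-1}\}$ associated with distinct exit states are disjoint. The total mass of $\mu$ is $|\vec E|$, and the states from which the walk crosses into $z$ have mass $(\deg z)/\kappa$. This gives \eqref{E-Kac}.
\end{proof}

\subsection{The flux across a cut}

For the simple random walk, the flux between the two ends of a path of length $L$ is $1/L$. The kinetic walk does better for the following reason. The sum of the counters along a path records the difference between the numbers of turns made at its two ends. At equilibrium this sum is of order $M\sqrt L$, so one end cannot be neglected for long.

\begin{thm}\label{T-flux}
Let $A\subset T$. Suppose that a vertex of $A$ is joined to a vertex of $T\setminus A$ by a path with at most $L$ edges, that all degrees are at most $\Delta$, and that $M\geq2L\Delta+1$. Then, for every rotation $\sigma$,
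\[F_\sigma(A,T\setminus A)\ \geq\ \frac1{12\sqrt{L\ln(8L|\vec E|)}}\,.\]
\end{thm}

\begin{proof}
Write $\Phi=\Phi_\sigma$ and $F=F_\sigma(A,T\setminus A)$. Let $e_1,\dots,e_l$, with $l\leq L$, be the oriented edges of a self-avoiding path from $A$ to $T\setminus A$. For $1\leq i<l$, the edges $\bar e_i$ and $e_{i+1}$ are distinct and have the same origin. Set $\psi=1$ on the edges $\sigma\bar e_i,\sigma^2\bar e_i,\dots,e_{i+1}$, for each such $i$, and $\psi=0$ on all other edges. Then
\[\psi(\sigma e)-\psi(e)\ =\ \sum_{i=1}^{l-1}\big(\1_{\{e=\bar e_i\}}-\1_{\{e=e_{i+1}\}}\big)\,.\]
Define
\[Y(e,a)\ =\ \psi(e)+\sum_{i=1}^la_{e_i}\,.\]
If the step from $\omega=(e,a)$ is not a crossing, the sum of the counters changes by $\sum_{i=1}^l(\1_{\{e=e_i\}}-\1_{\{e=\bar e_i\}})$, so that
\begin{equation}\label{E-Y}
Y(\Phi\omega)-Y(\omega)\ =\ \1_{\{e=e_1\}}-\1_{\{e=\bar e_l\}}\,.
\end{equation}
If the step is a crossing, $Y$ changes by at most $1$, and it changes only if $e$ has an endpoint in the interior of the path. These crossing states have mass at most $2L\Delta/\kappa$.

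Set $\chi(\omega)=1$ if the sequence $\omega,\Phi^{-1}\omega,\Phi^{-2}\omega,\dots$ contains a state with a terminal position and the first such position is in $A$. Set $\chi(\omega)=0$ otherwise. In particular $\chi=1$ when $e=e_1$, and $\chi=0$ when $e=\bar e_l$. By \eqref{E-Y} and the assumption on $M$,
\[\int\chi\,(Y\circ\Phi-Y)\,\dd\mu\ \geq\ 1-\frac1\kappa-\frac{2L\Delta}\kappa\ \geq\ \frac12\,.\]
Since $\Phi$ preserves $\mu$, the left-hand side equals $\int Y(\chi\circ\Phi^{-1}-\chi)\,\dd\mu$. Hence
\begin{equation}\label{E-B}
\int_B|Y|\,\dd\mu\ \geq\ \frac12\,,\qquad B=\{\chi\circ\Phi^{-1}\neq\chi\}\,.
\end{equation}
The function $\chi$ passes from $1$ to $0$ exactly at the ends of the excursions from $A$ to $T\setminus A$. On each cycle of $\Phi$ it passes from $0$ to $1$ equally often. Thus $\mu(B)=2F/\kappa$.

Every state of $B$ is reached by a crossing, so $B$ is contained in the union over $e\in\vec E$ of the sets $B_e=\{(\sigma\bar e,a):a_e=M\}$. Each $B_e$ has mass $1/\kappa$. Conditionally on $B_e$, the counters of the path are independent and uniform, except for at most one of them which is $\pm M$. By Hoeffding's inequality, for $r>0$,
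\[\mu\big(B_e\cap\{|Y|>1+M+Mr\}\big)\ \leq\ \frac2\kappa\,e^{-r^2/(2L)}\,.\]
As $|Y|\leq1+LM\leq L\kappa$, we get
\[\int_B|Y|\,\dd\mu\ \leq\ (1+M+Mr)\frac{2F}\kappa+2L|\vec E|e^{-r^2/(2L)}\ \leq\ (r+2)F+2L|\vec E|e^{-r^2/(2L)}\,.\]
Choose $r=\sqrt{2L\ln(8L|\vec E|)}$. Then $r\geq2$ and the last term is $1/4$. Together with \eqref{E-B}, this gives $F\geq1/(8r)$, which implies the claim.
\end{proof}

The bound uses nothing about the graph away from the path, apart from the logarithm of its size.

\section{Coarse-graining a Markov kernel}\label{S-coarse}

\subsection{Kernels, samplers and marks}

Fix an even integer $\alpha\geq10$. From now on $n$ is larger than a constant depending on $\alpha$. Let $q$ be the power of $2$ such that $40\log_2n\leq q<80\log_2n$, and set
\[k=q^\alpha\,,\qquad\lambda=q^3\sqrt k\,,\qquad\gamma=q/\lambda\,,\qquad M=27k\lambda\,.\]
We write $q^{O(1)}$ for a quantity bounded by a power of $q$ whose exponent depends only on $\alpha$.

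A \emph{kernel} is a symmetric stochastic matrix $P$ on a finite set $V$, whose elements are named by binary strings of a common length $O(\log n)$. It is \emph{well connected} if
\[P(A,V\setminus A)\ \geq\ \gamma\qquad\text{for all }\emptyset\neq A\subsetneq V\,.\]
A kernel is never stored. It is given by a \emph{sampler}, that is, a procedure which receives $x$ and returns an element with law $P(x,\cdot)$, using fresh random bits at each call. If $c(x)$ is the mean running time of this call, the \emph{work} of the sampler is
\[W(P)\ =\ \sum_{x\in V}c(x)\,.\]
Only this sum will be controlled, and not the individual costs.

Subsets are selected by hashing. If $1/p\leq n^{O(1)}$ is a power of $2$, a \emph{marking with parameter $p$} consists of $q$ independent uniform affine maps over $\mathbb F_2$, from names to $\mathbb F_2^{\log_2(1/p)}$. A name is \emph{marked} if one of the maps vanishes on it. A marking is stored in $q^{O(1)}$ bits and evaluated in time $q^{O(1)}$. A given name is marked with probability at most $qp$. Each map takes pairwise independent uniform values, so by Chebyshev's inequality it vanishes somewhere on a given set of at least $2/p$ names with probability at least $1/2$. Consequently,
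\begin{equation}\label{E-hit}
\Pro(\text{a given set of at least $2/p$ names contains no marked name})\ \leq\ 2^{-q}\leq n^{-40}\,.
\end{equation}

All the random variables below can be sampled exactly from random bits by rejection, in mean time $q^{O(1)}$. For a Poisson variable with mean $1$, draw $j\geq0$ with probability $2^{-j-1}$ and accept it with probability $2^{j-1}/j!$.

\subsection{Sampling a graph by thinning}\label{S-thin}

Let $P$ be a kernel on $V$. We associate with it a random graph $H$. Each $x\in V$ gives a \emph{star}, made of a centre joined to $\lambda$ \emph{ports} $(x,1),\dots,(x,\lambda)$. In addition, any two distinct ports $(x,i)$ and $(y,j)$ are joined with probability $1-e^{-P(x,y)/\lambda}$, independently for all pairs. The degree of a port is stochastically at most $1$ plus a Poisson variable with mean $1$. Let $\sigma$ be the rotation that orders the neighbours of each vertex cyclically by their names.

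The graph is revealed one port at a time. To \emph{open} a port $z=(x,i)$, draw a Poisson number, with mean $1$, of independent ports $(y,j)$, where $y$ has law $P(x,\cdot)$ and $j$ is uniform. Discard those which are equal to $z$ or were opened earlier, join $z$ to the others, and record these edges. A port is opened at most once.

\begin{prop}\label{P-thin}
If ports are opened in any order, possibly depending on what has been revealed, the result has the same law as if one drew $H$ in advance and looked at the edges of the same ports. If $|V|\leq n^3$ and $P$ is well connected, then $H$ is connected with probability at least $1-1/n$.
\end{prop}

\begin{proof}
When $(x,i)$ is opened, the numbers of times the various ports $(y,j)$ are drawn are independent Poisson variables with means $P(x,y)/\lambda$, independent of the past. A pair of ports is decided when the first of the two is opened, and never again. Since $P$ is symmetric, it becomes an edge with the required probability whichever port comes first. This proves the first claim.

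The second claim is a standard sampling fact, see \cite{Karger}, and we include a proof. Two distinct stars $x$ and $y$ are adjacent with probability $1-e^{-\lambda P(x,y)}$, independently for all pairs. This graph on $V$ is the union of $q$ independent graphs with edge probabilities $1-e^{-P(x,y)/\gamma}$. Each of them contains an edge across a given non-trivial cut with probability at least $1-e^{-1}\geq1/2$. Add them one at a time. If there are currently $N\geq2$ components, then on average at least $N/2$ of them receive an outgoing edge, and the number of components drops by at least $N/4$ on average. So the mean of $N-1$ is multiplied by at most $3/4$ in each round. The final graph is disconnected with probability at most $n^3(3/4)^q\leq1/n$.
\end{proof}

\subsection{The coarse kernel}

Suppose that $V$ has one or two \emph{distinguished} elements. Draw a marking of the ports with parameter $1/(k\lambda)$. Let $T$ consist of the marked ports and of the ports $(x,1)$ with $x$ distinguished. The latter are the distinguished elements of $T$.

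The marking being fixed, we define a transition matrix $P'$ on $T$ by the following sampler. Given $z\in T$, it works with a new copy of $H$, initially unexplored.
\begin{enumerate}
\item Open $z$ and draw $i$ uniformly in $\cco1,q\ccf$. Unless $i\leq\deg z\leq q$, return $z$.
\item Let $e$ be the $i$-th edge leaving $z$, and choose $\sigma$ or $\sigma^{-1}$ with equal probabilities. With this rotation, run an excursion with law $\Pro_e$ and terminal set $T$. Each port is opened when the walk first enters it, and each counter is drawn when it is first read.
\item Let $z'$ be the end of the excursion. Return $z'$ if $\deg z'\leq q$, and $z$ otherwise.
\end{enumerate}
The edges and counters are kept in balanced search trees, and are erased when the call returns. We say that the call \emph{overflows} if it opens more than $2k\lambda+1$ ports, or if one of its openings draws more than $q$ ports. Until it overflows, a call stores $q^{O(1)}$ bits besides the memory used by the sampler of $P$. Indeed, a centre can only be entered from an opened port of its star. For now, an overflow does not interrupt the call.

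\begin{thm}\label{T-coarse}
Suppose that $\lambda|V|\leq n^3$.
\begin{enumerate}
\item For every marking, $P'$ is a kernel and
\begin{equation}\label{E-work}
W(P')\ \leq\ 2\lambda\,W(P)+q^{O(1)}\lambda|V|\,.
\end{equation}
Moreover $|T|\leq\lambda|V|$ and $\E|T|\leq(q/k)|V|+2$.
\item If $P$ is well connected then, with probability at least $1-n^{-2}$ over the marking, $P'$ is well connected and, for every $z\in T$, a call at $z$ overflows with probability at most $n^{-10}$.
\end{enumerate}
\end{thm}

\begin{proof}
The bounds on $|T|$ are immediate. By Proposition~\ref{P-thin}, for $z\neq z'$,
\begin{equation}\label{E-Pprime}
P'(z,z')\ =\ \frac1{2q}\,\E\Big[\1_{\{\deg z\leq q,\ \deg z'\leq q\}}\big(F_\sigma(z,z')+F_{\sigma^{-1}}(z,z')\big)\Big]\,,
\end{equation}
where the expectation is over $H$. This is symmetric by Proposition~\ref{P-exc}.

To bound the work, consider one call at each $z\in T$. Given $H$, each edge leaving $z$ is selected with probability at most $1/q$. A port $(x,i)$ is opened only if it is the starting point or if the walk crosses into it. By \eqref{E-Kac}, the mean number of calls that open it is at most $1+\E(\deg(x,i))/q\leq2$. The opening uses fresh randomness, so its mean cost given the past is at most $c(x)+q^{O(1)}$. Summing over the ports gives $2\lambda W(P)+q^{O(1)}\lambda|V|$. By \eqref{E-Kac} again, the mean total number of steps of the walks is at most $\kappa\E|\vec E|/q\leq3\kappa\lambda|V|/q$. Each step costs $q^{O(1)}$ apart from the openings. This proves \eqref{E-work}.

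Suppose now that $P$ is well connected. Call $H$ \emph{good} if it is connected, all its ports have degree at most $q$, and each of its vertices is within distance $6k$ of $T$. The first two conditions do not involve the marking. They hold together with probability at least $1-1/n-n^3/q!\geq3/4$.

Fix a connected $H$ and a star $x$, and consider the first $\min(2k,|V|)$ stars met by a breadth-first search from $x$ in the graph of stars. The centres of adjacent stars are at distance at most $3$. So all the ports of these stars are within distance $6k$ of every vertex of the star $x$. If $|V|\leq2k$, they include a distinguished port. Otherwise there are $2k\lambda$ of them, and \eqref{E-hit} applies. Thus, over both $H$ and the marking, the probability that $H$ is connected and violates the third condition is at most $n^{-37}$. By Markov's inequality, outside a set of markings of probability $4n^{-37}$, the graph $H$ is good with conditional probability at least $1/2$.

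Fix such a marking, a set $\emptyset\neq A\subsetneq T$ and a good $H$. Assign each vertex to a nearest terminal. As $H$ is connected, some edge has one endpoint assigned to $A$ and the other to $T\setminus A$. Hence these two sets are at distance at most $12k+1\leq13k$. Theorem~\ref{T-flux} applies with $L=13k$ and $\Delta=\lambda$. Since $|\vec E|\leq(q+1)n^3$, we have $\ln(8L|\vec E|)\leq4\ln n\leq q/13$ for large $n$. Therefore
\[F_{\sigma^{\pm1}}(A,T\setminus A)\ \geq\ \frac1{12\sqrt{kq}}\,.\]
With \eqref{E-Pprime}, this yields for large $n$
\[P'(A,T\setminus A)\ \geq\ \frac1{24\,q^{3/2}\sqrt k}\ \geq\ \frac1{q^2\sqrt k}\ =\ \gamma\,.\]

It remains to control overflows. Fix any port $z$. Draw $H$, the index $i$, the rotation and the environment as in a call at $z$, but let the walk run forever. List the ports other than $z$ in the order of their first visits, the list being empty if the call stops at its first step. This experiment does not involve the marking. By \eqref{E-hit}, with probability at least $1-n^{-40}$, either the list has fewer than $2k\lambda$ entries or one of its first $2k\lambda$ entries is marked. In both cases, if $z\in T$, the actual call opens at most $2k\lambda+1$ ports. By Markov's inequality and a union bound over $z$, outside a set of markings of probability $n^{-26}$, every call has probability at most $n^{-11}$ of opening more ports than that. Finally, the probability that one of the first $2k\lambda+1$ openings draws more than $q$ ports is at most $(2k\lambda+1)/q!\leq n^{-11}$.
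\end{proof}

The stars are what allows the construction to be repeated. They provide $\lambda$ samples for each element of $V$, which compensates for the smallness of $\gamma$, but they multiply distances only by $3$. The flux in Theorem~\ref{T-flux} depends on distances and not on volumes, so $P'$ satisfies the same cut condition as $P$.

\section{Undirected connectivity}\label{S-algo}

We may assume that $s\neq t$ and that $s$ is not isolated. The algorithm never leaves the connected component of $s$, and we now denote this component by $G$. The parameters $n$ and $m$ are still those of the whole input.

\subsection{The first kernel}

Let $b$ be the power of $2$ such that $m/n\leq b<2m/n$. Draw a marking of the vertices with parameter $1/b$. Let $V_0$ consist of the marked vertices of $G$, of $s$, and of $t$ if it belongs to $G$. The vertices $s$ and, if present, $t$ are the distinguished elements.

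Consider the continuous-time walk on $G$ which jumps along the edge $xy$ at rate
\[w_{xy}\ =\ 1+\frac b{\max(\deg x,\deg y)}\]
and is killed at rate $1$ while in $V_0$. For $x,y\in V_0$, let $P_0(x,y)$ be the probability that the walk started at $x$ is killed at $y$. To sample from $P_0$, choose at the current vertex $x$ one of the following three actions, with probabilities proportional to $\deg x$, $b$ and $\1_{V_0}(x)$, and repeat.
\begin{itemize}
\item Move to a uniform neighbour.
\item Propose a uniform neighbour $y$, and move there with probability $\min(1,\deg x/\deg y)$.
\item Stop and return $x$.
\end{itemize}
This uses $q^{O(1)}$ bits of memory.

\begin{prop}\label{P-base}
For every marking, $P_0$ is a kernel and $W(P_0)\leq q^{O(1)}m$. Moreover $\E|V_0|\leq qn^2/m+2$, and $P_0$ is well connected with probability at least $1-n^{-2}$.
\end{prop}

\begin{proof}
The bound on $\E|V_0|$ is immediate. Let $\mathcal L$ be the Laplacian of $G$ with conductances $w$, and let $\Pi$ be the multiplication by $\1_{V_0}$. The Green function of the killed walk is the symmetric matrix $\mathcal G=(\mathcal L+\Pi)^{-1}$. It satisfies $\mathcal G\1_{V_0}=1$, and $P_0$ is its restriction to $V_0\times V_0$. So $P_0$ is a kernel. Summed over the starting points, the mean number of actions is at most
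\[\sum_{x\in V_0}\sum_y\mathcal G(x,y)(\deg y+b+1)\ =\ \sum_y(\deg y+b+1)\ \leq\ 5m\,.\]

For a vertex $x$, let $B_x$ be the set of the first $2b$ vertices of a breadth-first search from $x$, or the whole of $G$ if it has fewer vertices. By \eqref{E-hit}, with probability at least $1-n^{-2}$, every $B_x$ meets $V_0$. Suppose that this is the case, and let $x=x_0,\dots,x_l$ be a shortest path from $x$ to a point of $B_x\cap V_0$. All the neighbours of $x_0,\dots,x_{l-2}$ belong to $B_x$, and a vertex is adjacent to at most three vertices of a shortest path. Hence $\sum_{i\leq l-2}\deg x_i\leq6b$. Give each edge $yz$ the length
\[\frac1{w_{yz}}\ \leq\ \min\Big(1,\frac{\deg y+\deg z}b\Big)\,.\]
The last two edges of the path have total length at most $2$, and the others at most $12$. So every vertex is within length $14$ of $V_0$.

Let $\emptyset\neq A\subsetneq V_0$. Assigning each vertex to a nearest point of $V_0$, we find $u\in A$ and $v\in V_0\setminus A$ joined by a path of length at most $29$. Set $f=\mathcal G\1_A$. From $(\mathcal L+\Pi)f=\1_A$ we get
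\[\langle f,\mathcal Lf\rangle+\sum_{x\in V_0}\big(f(x)-\1_A(x)\big)^2\ =\ |A|-\langle f,\1_A\rangle\ =\ P_0(A,V_0\setminus A)\,.\]
Write $1=(1-f(u))+(f(u)-f(v))+f(v)$ and expand the middle term along the path. By the Cauchy--Schwarz inequality, the left-hand side above is at least $1/31$, which is larger than $\gamma$.
\end{proof}

\subsection{The algorithm and its complexity}

\begin{thm}\label{T-main}
For every $\varepsilon>0$ there are a constant $C$ and a randomized algorithm with the following properties. Given a graph, two vertices $s$ and $t$, and an integer $S\geq1$, it always halts within space $O(S\log^Cn)$ and time
\[O\left(m\,\Big(1+\frac{n^2}{mS}\Big)^{1/2+\varepsilon}\log^Cn\right).\]
If $s$ and $t$ are not connected, it answers no. If they are connected, it answers yes with probability at least $1/2$.
\end{thm}

\begin{proof}
Choose an even $\alpha\geq10$ such that
\[\theta\ :=\ \frac{\alpha/2+4}{\alpha-1}\ \leq\ \frac12+\varepsilon\,,\]
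and note that $\theta\leq1$. Inputs of bounded size are handled by a breadth-first search. Otherwise compute $m$, set $R=\max(1,n^2/(mS))\leq n$, and let $J\geq0$ be the smallest integer with $(k/q)^J\geq R$. Then $J\leq q$. Since $2\lambda\leq q^{\alpha/2+4}=(k/q)^\theta$,
\begin{equation}\label{E-J}
(2\lambda)^J\ \leq\ (kR)^\theta\ \leq\ kR^\theta\,.
\end{equation}

Draw and store $J+1$ independent markings. The first one defines $(V_0,P_0)$. The others define $(V_{j+1},P_{j+1})$ from $(V_j,P_j)$ by the construction of Section~\ref{S-coarse}, for $j<J$. The elements of $V_j$ are named in $\cco1,n\ccf\times\cco1,\lambda\ccf^j$. By \eqref{E-J}, $\lambda|V_j|\leq n\lambda^{J+1}\leq n^3$ for all $j\leq J$, so Theorem~\ref{T-coarse} applies at each level.

The algorithm keeps a list of discovered elements of $V_J$, which initially contains $(s,1,\dots,1)$. It processes each element $x$ of the list once, by drawing a Poisson number, with mean $\lambda$, of samples from $P_J(x,\cdot)$ and adding the new ones to the list. It answers yes if $(t,1,\dots,1)$ appears, and no otherwise. The first coordinate of every element ever produced lies in the component of $s$, so a positive answer is always correct.

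Suppose that $t$ belongs to $G$, and consider first this algorithm without any limit on its resources. By Proposition~\ref{P-base} and Theorem~\ref{T-coarse}, with probability at least $1-(J+1)n^{-2}$ over the markings, all the kernels are well connected and every call at levels $1,\dots,J$ overflows with probability at most $n^{-10}$. We call such markings \emph{regular}. As in the proof of Proposition~\ref{P-thin}, the samples that fall on unprocessed elements reveal the component of $(s,1,\dots,1)$ in the graph of stars associated with $P_J$. The other samples are already in the list. So, for regular markings, the answer is yes with probability at least $1-1/n$.

We turn to the resources. Iterating \eqref{E-work} with $|V_j|\leq n\lambda^j$ gives, for all markings,
\[W(P_J)\ \leq\ (2\lambda)^J\big(W(P_0)+q^{O(1)}n\big)\ \leq\ q^{O(1)}m\,R^\theta\,.\]
Each element is processed at most once, with fresh randomness. Hence the mean running time is at most $\lambda(W(P_J)+q^{O(1)}|V_J|)$, plus the cost of the initialization, and this is bounded by an explicit quantity $t_*=q^{O(1)}mR^\theta$. For large $n$ we have $8t_*\leq n^3$. The bounds on the mean sizes give
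\[\E|V_J|\ \leq\ \Big(\frac qk\Big)^J\frac{qn^2}m+4\ \leq\ 2qS\,.\]

We now stop the algorithm, with the answer no, as soon as its running time exceeds $8t_*$, or its list has more than $16qS$ entries, or a call overflows. By Markov's inequality, each of the first two events has probability at most $1/8$. At most $n^3$ calls are started within the time limit. For regular markings, each of them overflows with probability at most $n^{-10}$, conditionally on the history before it starts. Altogether, the probability of a wrong answer is at most
\[\frac{J+1}{n^2}+\frac1n+\frac18+\frac18+\frac1{n^7}\ \leq\ \frac12\,.\]
At any time, at most one call is active at each level. The markings and the active calls therefore occupy $q^{O(1)}$ bits, and the list occupies $q^{O(1)}S$ bits. Since $q=O(\log n)$ and $\theta\leq1/2+\varepsilon$, the proof is complete.
\end{proof}

Taking $S=1$ gives time $\tilde O(n^{1+2\varepsilon}m^{1/2-\varepsilon})$ in polylogarithmic space. This is polynomially smaller than $n^2$ whenever $m\leq n^{2-c}$ for some $c>0$, and it is $\tilde O(n^{3/2+\varepsilon})$ for graphs of bounded degree. Independent repetitions make the probability of error polynomially small, at the cost of one more logarithm in the running time.

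Two limitations should be noted. The exponent $C$ is of order $1/\varepsilon$, so the theorem says nothing about space $O(\log n)$. We also do not claim that the exponent $1/2$ is optimal. It comes entirely from Theorem~\ref{T-flux}, and we do not know whether another local dynamics achieves a larger flux on all graphs, nor whether almost linear time is possible in polylogarithmic space.

\end{document}
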